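\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\tr}{tr}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}

\title{Testing and reconstruction for planted partition models: the critical window}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the symmetric two block stochastic block model on $n$ nodes when its signal to noise ratio $t$ is close to the Kesten--Stigum value $1$. The model is known to be contiguous to an Erd\H{o}s--R\'enyi graph for fixed $t<1$ and asymptotically singular to it for fixed $t>1$. We describe the transition itself, for all average degrees from any constant larger than $1$ up to order $n$. It takes place in a window of width $n^{-1/3}$. In this window the log likelihood ratio is asymptotically normal under both models, with mean $\pm\frac1{12}\log n$ and variance $\frac16\log n$. The best test has error $n^{-1/48+o(1)}$, and the best estimate of the labeling has root mean square overlap of order $n^{-1/6}$. The overlap of a posterior sample with the truth, multiplied by $n^{1/3}$, has a limit law which does not depend on the degree. We also find the relative entropy up to $o(1)$ in the window, and the exact asymptotics of the mean square overlap on both sides of it.
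\end{abstract}

\section{Introduction}
The stochastic block model is the standard model of a network with hidden communities. One asks whether the presence of the communities can be detected from the graph, and whether they can be estimated. This paper deals with its simplest instance, the planted partition model.

\begin{definition}
In the model $\mathcal G(n,p,q)$ the nodes $1,\dots,n$ receive independent uniform labels $\sigma_i\in\{\pm1\}$. Given the labels, pairs are joined independently, with probability $p$ when their labels agree and $q$ when they differ.
\end{definition}

Let $p_n=a_n/n$, $q_n=b_n/n$, $\hat p_n=(p_n+q_n)/2$ and
\[
t=t_n:=\frac{(a_n-b_n)^2}{2(1-\hat p_n)(a_n+b_n)}.
\]
Decelle et al.\ \cite{DKMZ} predicted that both problems have their threshold at $t=1$. For fixed $a_n,b_n$, Mossel et al.\ \cite{MNS} proved contiguity to the Erd\H{o}s--R\'enyi graph and non-reconstruction below the threshold, and singularity above it. Reconstruction above the threshold is due to Massouli\'e \cite{Mas} and Mossel et al.\ \cite{MNS2}. Banerjee \cite{Ban} proved the contiguity, singularity and non-reconstruction theorems for growing degrees. His paper is our starting point.

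Much has been added since. Banerjee and Ma \cite{BM} constructed optimal tests for growing degrees. Mossel, Sly and Sohn \cite{MSS} proved contiguity below the reconstruction threshold for general sparse block models. They also note that at the threshold of the two block model detection is possible although reconstruction is not. The mutual information is known up to $o(n)$ by Deshpande et al.\ \cite{DAM} and Yu and Polyanskiy \cite{YP}. These results do not give the width of the transition, nor the rates for testing and estimation inside it.

The corresponding questions for the Sherrington--Kirkpatrick (SK) model were answered only recently. After work of Talagrand \cite[Section 11.7]{Tal} and Dey and Kang \cite{DK} on the high temperature side, Du and Huang \cite{DH1,DH2} proved that the critical free energy is asymptotically normal with variance $\frac16\log n$, and found the limit law of the overlap on the scale $n^{-1/3}$. Cheng et al.\ \cite{CLSX} treated the free energy on both sides of the critical point, allowing disorder with vanishing third moment and bounded fourth moment. In statistical terms these papers concern the null law of a dense analogue of our problem. They do not cover the planted law, or sparse graphs, whose standardized edge variables have a fourth moment of order $n$.

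Here we determine the critical behavior of the planted partition model at all densities at once. The second moment method of \cite{MNS,Ban} does not suffice: at $t=1$ the second moment is dominated by overlaps of order $n^{-1/4}$, whereas typical overlaps are of order $n^{-1/3}$. We use it only for a rough first bound. We then apply the cavity method (see \cite{Tal}, and \cite{EKJ} for its use with likelihood ratios) to the Erd\H{o}s--R\'enyi law tilted by a power of the likelihood ratio. The main new step is Proposition \ref{prop:main}. Two cavity identities show that a moment of the overlap which is too large obeys a differential inequality in $t$ that forces it to blow up. Once the overlap is controlled, the graph can be compared with a Gaussian model. In the Gaussian model we identify the limit by adapting the sphere to cube comparison and the conditioned Gaussian representation of Du and Huang \cite{DH1,DH2}.

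Section \ref{sec:res} states the results. Section \ref{sec:exp} develops the two expansions that we need, and Section \ref{sec:mom} bounds the moments of the overlaps. Sections \ref{sec:frac} and \ref{sec:univ} complete the proofs concerning the likelihood ratio and the posterior. Section \ref{sec:rec} treats reconstruction. The random matrix arguments are in the Appendix.

\section{Our results}\label{sec:res}
Let $\PP_n$ and $\PP_n'$ be the laws of the graph $G$ under $\mathcal G(n,p_n,q_n)$ and $\mathcal G(n,\hat p_n,\hat p_n)$, and let $Y_n=d\PP_n/d\PP_n'$. Passing to the complement of $G$ if necessary, we take $\hat p_n\le\frac12$. We assume throughout that for some fixed $\lambda_0\in(0,1)$
\begin{equation}\label{ass}
|\lambda_n|\le\lambda_0,\qquad\text{where }\lambda_n:=\frac{a_n-b_n}{a_n+b_n}.
\end{equation}
Since $t=n\hat p_n\lambda_n^2/(1-\hat p_n)$, for $t\to1$ this only says that the average degree stays above a constant larger than $1$. Put $w_n=n^{1/3}(t-1)$ and
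\[
v=-\tfrac12\log\max(1-t,\,n^{-1/3}),\qquad
\rho=\begin{cases}(n(1-t))^{-1/2}&\text{if }w_n\le-1,\\ n^{-1/3}&\text{if }|w_n|\le1,\\ t-1&\text{if }w_n\ge1.\end{cases}
\]
Below, $\ep_0>0$ is a constant depending only on $\lambda_0$, and $n$ is large.

\begin{theorem}\label{thm:lr}
i) There is $C=C(\lambda_0)$ such that for all $t\le1+\ep_0$ and $n^{-1/4}\le\alpha\le1$,
\[
\Big|\log\E_{\PP_n'}[Y_n^\alpha]+\frac{\alpha(1-\alpha)}2\,v\Big|\le C\alpha(1-\alpha)\big(1+n(t-1)_+^3\big).
\]
ii) If $t\to1$ and $n(t-1)_+^3=o(\sqrt{\log n})$, then
\[
\frac{\log Y_n+v/2}{\sqrt v}\,\Big|\,\PP_n'\ \stackrel d\to N(0,1),\qquad
\frac{\log Y_n-v/2}{\sqrt v}\,\Big|\,\PP_n\ \stackrel d\to N(0,1).
\]
iii) If $|w_n|\le K$, the least possible sum of the two error probabilities of a test satisfies
\[
n^{-1/48}e^{-C\sqrt{\log n}}\le1-\mathrm{TV}(\PP_n,\PP_n')\le Cn^{-1/48},\qquad C=C(\lambda_0,K).
\]
\end{theorem}

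Let $\sigma'$ be a sample from the posterior law of $\sigma$ given $G$, and let $R=\frac1n\sum_i\sigma_i\sigma_i'$. Then $1-\E R^2$ is the least mean square error per entry in estimating the matrix $(\sigma_i\sigma_j)$.

\begin{theorem}\label{thm:ov}
For $t\le1+\ep_0$ and every $m\ge1$ we have $\E|R|^m\le C(\lambda_0,m)\rho^m$. If $t\to1$, then the following hold.

\noindent i) If $w_n\to-\infty$, then $\E R^2\sim\frac1{n(1-t)}$.

\noindent ii) If $w_n\to w\in\mathbb R$, then $n^{1/3}R$ converges in distribution, and with all moments, to a random variable $Q_w$ whose law depends only on $w$.

\noindent iii) If $w_n\to\infty$, then $\E R^2\sim(t-1)^2$.
\end{theorem}

The law of $Q_w$ is given in Definition \ref{def:Q} in terms of the stochastic Airy operator. The degree is visible in the relative entropy, but only through an additive constant.

\begin{theorem}\label{thm:kl}
i) If $w_n\to w\in\mathbb R$ and $\lambda_n\to\lambda$, then
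\[
\mathrm{KL}(\PP_n\|\PP_n')=\tfrac1{12}\log n+\Phi(w)+c(\lambda)+o(1),
\]
where
\[
\Phi(w)=-\frac38+\frac14\lim_{K\to\infty}\Big(\int_{-K}^w\E Q_u^2\,du-\log K\Big),\qquad
c(\lambda)=\sum_{k\ge3}\frac{(-1)^k}{k(k-1)}\sum_{l\ge3}\frac{\lambda^{(k-2)l}}{2l}.
\]
ii) If $t\to1$ and $w_n\to\infty$, then $\mathrm{KL}(\PP_n\|\PP_n')=\frac1{12}\log n+(\frac1{12}+o(1))\,n(t-1)^3$.
\end{theorem}

As in \cite{Ban}, let $\mathrm{ov}(\sigma,\hat\sigma)=\frac1n\sum_i\sigma_i\hat\sigma_i-\frac1{n^2}\sum_i\sigma_i\sum_i\hat\sigma_i$.

\begin{theorem}\label{thm:rec}
If $t\le1+\ep_0$, every estimate $\hat\sigma(G)\in\{\pm1\}^n$ satisfies $\E[\mathrm{ov}(\sigma,\hat\sigma)^2]\le C(\lambda_0)\rho$. If $t\to1$ and $w_n$ is bounded below, there are estimates with $\liminf\rho^{-1}\E[\mathrm{ov}(\sigma,\hat\sigma)^2]>0$.
\end{theorem}

\begin{remark}
The contiguity, singularity and non-reconstruction statements of \cite{Ban} follow. For any event $E$, H\"older's inequality gives
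\[
\E_{\PP_n'}Y_n^\alpha\le\PP_n(E)^\alpha\PP_n'(E)^{1-\alpha}+\PP_n(E^c)^\alpha\PP_n'(E^c)^{1-\alpha}.
\]
When $\limsup t<1$, Theorem \ref{thm:lr} i) with $\alpha$ near $0$ and near $1$ therefore gives mutual contiguity. Singularity at $t=1$ implies singularity for larger $t$, since resampling edges lowers $t$. Theorem \ref{thm:rec} gives non-reconstruction whenever $\limsup t\le1$.
\end{remark}

\begin{remark}
Assumption \eqref{ass} cannot be dropped from Theorem \ref{thm:lr} i). Indeed, letting $\alpha\uparrow1$ there gives $\mathrm{KL}=\frac1{12}\log n+O(1)$ at $t=1$, while $c(\lambda)=(\log2-\frac34)\log\frac1{1-\lambda}+O(1)$ as $\lambda\uparrow1$. We do not determine the subpolynomial factor in Theorem \ref{thm:lr} iii), we do not treat $\alpha<n^{-1/4}$, and we do not claim that the estimate in Theorem \ref{thm:rec} is computable in polynomial time.
\end{remark}

\section{Expansions in one edge and in one node}\label{sec:exp}
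We work in a larger class of models. For a pair $e=\{i,j\}$ write $\sigma_e=\sigma_i\sigma_j$.

\begin{definition}
For a random variable $\xi$ put $\kappa_k=n\E\xi^k$ and $t=\kappa_2$. Its law is \emph{admissible} if $\E\xi=0$, $|\xi|\le\lambda_0$ and $t\le1+\ep_0$. Given independent copies $\xi_e$ of $\xi$, let
\[
Y=2^{-n}\sum_\sigma\prod_e(1+\xi_e\sigma_e).
\]
Let $\la\cdot\ra$ denote the average over independent \emph{replicas} $\sigma^1,\sigma^2,\dots$, each drawn with probability proportional to $\prod_e(1+\xi_e\sigma_e)$. For a function $f$ of the replicas and $n^{-1/4}\le\alpha\le1$, put
\[
N(f)=\E[Y^\alpha\la f\ra],\qquad\nu(f)=N(f)/N(1),\qquad\|f\|_m=\nu(|f|^m)^{1/m}.
\]
\end{definition}

The block model is the case $\xi_e=\lambda_n(x_e-\hat p_n)/(1-\hat p_n)$, where $x_e$ are the edge indicators under $\PP_n'$. Then $Y=Y_n$ and the two meanings of $t$ agree. In general, $\alpha=1$ describes the \emph{planted model}: $\sigma$ is uniform, and one observes independent $\xi_e$ whose laws are tilted by $1+\xi_e\sigma_e$. There $\la\cdot\ra$ is the posterior, and the true labeling is distributed as one more replica.

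To \emph{rescale} a law to $t'$ means to replace $\xi$ by $\xi\sqrt{t'/t}$. Derivatives in $t$ refer to this operation. Fix $\lambda_1\in(\lambda_0,1)$. We choose $\ep_0<\frac12$ so small that all admissible laws, and the rescalings to $t'\le1+2\ep_0$ of those with $t\ge1-\ep_0$, satisfy
\begin{equation}\label{weak}
\E\xi=0,\qquad|\xi|\le\lambda_1,\qquad\kappa_2\le2,\qquad|\kappa_k|\le\lambda_1\quad(k\ge3).
\end{equation}
The lemmas of Sections \ref{sec:exp} and \ref{sec:mom} use only \eqref{weak}. Note that $|\kappa_k|\le t\lambda_1^{k-2}$.

For a finite set $T$ of replica indices put $\sigma_i^T=\prod_{a\in T}\sigma_i^a$, $\sigma_e^T=\prod_{a\in T}\sigma^a_e$ and $R_T=\frac1n\sum_i\sigma_i^T$. We write $R=R_{12}$. Errors will be measured by
\[
A=n^{-1/2}+\sum_{T\ne\emptyset}|R_T|,\qquad B=n^{-1/2}+\sum_{|T|\ne0,2}|R_T|,
\]
where $T\subset[r_0]=\{1,\dots,r_0\}$ and $r_0$ is fixed and large enough for the argument at hand. The constants in $O(\cdot)$ and $\lesssim$ may depend on $\lambda_0$, on numbers of replicas and on orders of moments. They do not depend on $n$, $\alpha$ or the law of $\xi$.

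For even $m$ we have $\la R_T^m\ra=n^{-m}\sum_{i_1,\dots,i_m}\la\sigma_{i_1}\cdots\sigma_{i_m}\ra^{|T|}$. This gives the following inequalities, which are familiar from diluted spin glasses \cite{GT}:
\begin{equation}\label{dom}
\la R_T^m\ra\le\la R^m\ra\ \ (|T|\ge2),\qquad\la R_T^m\ra\le\la R_{1234}^m\ra\ \ (|T|\ge4),\qquad\la R^2\ra\ge1/n.
\end{equation}

We first expand in one edge. Let $f$ depend on $r\ge0$ replicas and let $U_j=\{r+1,\dots,r+j\}$. A subscript $e$ on $Y$, $\la\cdot\ra$ or $N$ means that $\xi_e$ is set to $0$. We have
\[
Y^\alpha\la f\ra=Y_e^\alpha\Big\la f\prod_{a\le r}(1+\xi_e\sigma_e^a)\Big\ra_e\big(1+\xi_e\la\sigma_e\ra_e\big)^{\alpha-r}.
\]
Hence $N_e(|f|)\lesssim N(|f|)$, and we have the absolutely convergent expansion
\begin{equation}\label{edge}
N(f)=N_e(f)+\frac1n\sum_{T,j}\binom{\alpha-r}j\kappa_{|T|+j}\,N_e\big(f\sigma_e^{T\cup U_j}\big),
\end{equation}
where $T\subset[r]$, $j\ge0$ and $|T|+j\ge2$. Suppose that the law of $\xi$ moves by rescaling, or along the line segment between two laws. Summing the contributions of the edges, we get
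\begin{equation}\label{flow}
\dot N(f)=\sum_{T,j}\binom{\alpha-r}j\dot\kappa_{|T|+j}\,\Gamma(f;T\cup U_j),\qquad\Gamma(f;S):=\frac1n\sum_eN_e(f\sigma_e^S).
\end{equation}
By \eqref{edge} and the identity $\sum_e\sigma_e^S=(n^2R_S^2-n)/2$, for each fixed $S$
\begin{equation}\label{gam}
\Gamma(f;S)=\tfrac n2N(fR_S^2)+O(N(|f|)).
\end{equation}
Also $|\Gamma(f;T\cup U_j)|\le\Gamma(|f|;U_4)$ for $j\ge4$, because $|\la\sigma_e\ra_e|^j\le\la\sigma_e\ra_e^4$. As $nB^2\ge1$, it follows that
\begin{equation}\label{gam3}
|\Gamma(f;T\cup U_j)|\lesssim nN(|f|B^2)\qquad\text{uniformly in }T,j\text{ with }|T|+j\ge3.
\end{equation}

\begin{lemma}\label{lem:der}
For $f$ depending on two replicas,
\begin{align}
\frac d{dt}N(f)&=\frac n2N\Big(f\Big[R_{12}^2-(2-\alpha)(R_{13}^2+R_{23}^2)+\binom{\alpha-2}2R_{34}^2\Big]\Big)+O\big(nN(|f|B^2)\big),\label{der}\\
\frac d{dt}\log N(1)&=-\alpha(1-\alpha)\Big[\frac n4\nu(R^2)+O\big(n\nu(B^2)\big)\Big].\label{der0}
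\end{align}
\end{lemma}
\begin{proof}
Under rescaling $\dot\kappa_k=k\kappa_k/(2t)$. This equals $1$ for $k=2$, and $|\dot\kappa_k|\le k\lambda_1^{k-2}$ in general. Now use \eqref{flow}--\eqref{gam3} with $r=2$ and with $r=0$. In the second case $|\binom\alpha j|\le\alpha(1-\alpha)$ for $j\ge2$.
\end{proof}

Next we expand in the node $n$. Write $\tau_S=\sigma_n^S$ and $R_T^-=R_T-\tau_T/n$. For $r\ge2$ let
\[
\Theta_r=\sum_{c=3}^rR_{1c}R_{2c}-(r-\alpha)R_{1,r+1}R_{2,r+1}.
\]

\begin{lemma}\label{lem:cav}
Let $f$ be a function of the first $n-1$ coordinates of $r\ge2$ replicas, and let $\emptyset\ne S\subset[r]$. Then
\begin{align}
\nu(f\tau_S)&=\kappa_{|S|}\,\nu(fR_S)+O\big(\nu(|f|A^2)\big),\label{cav1}\\
\nu(f\tau_1\tau_2)&=t\nu(fR_{12})+t^2\nu(f\Theta_r)+O\big(\nu(|f|A(B+A^2))\big).\label{cav2}
\end{align}
\end{lemma}
\begin{proof}
A subscript $0$ will mean that all $\xi_{in}$ are set to $0$. Under $\la\cdot\ra_0$ the $\tau_a$ are independent uniform signs, independent of the other coordinates. Put $W_a=\prod_{i<n}(1+\xi_{in}\sigma_i^a\tau_a)$, $Z=\la W_1\ra_0$ and $\beta=\alpha-r\le-1$. For $g$ depending on $r$ replicas,
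\begin{equation}\label{cavrep}
N(g)=\E\big[Y_0^\alpha\la gW_1\cdots W_r\ra_0\,Z^\beta\big].
\end{equation}
Let $\E'$ integrate over the variables $\xi_{in}$ only.

\textbf{Step 1.} Let $b_1,\dots,b_l$ be bounded real exponents. Since $\E\xi=0$ and $|\xi|\le\lambda_1$, Taylor's formula shows that for $s\in\{\pm1\}^l$
\[
\E\prod_a(1+\xi s_a)^{b_a}=1+\frac1n\sum_{T\subset[l]}c_T\prod_{a\in T}s_a
\]
with bounded coefficients $c_T$. Therefore
\begin{equation}\label{prod}
\E'\prod_aW_a^{b_a}=\exp\Big(\sum_Tc_TR_T^-\tau_T\Big)+O(1/n).
\end{equation}
If all $b_a=1$, then $c_\emptyset=0$ and $c_T=\kappa_{|T|}$ for $T\ne\emptyset$. Changing one exponent $b_u$ from $1$ to $0$ amounts to averaging over $s_u$, so it deletes the terms with $u\in T$.

Now let $U$ be a set of indices with exponent $1$. Replace $W_u$ by $W_u-1$ for $u\in U$, and expand the exponential to second order in the terms with $T\ne\emptyset$. The error is $O(A^3+1/n)$. By inclusion and exclusion, only those monomials remain whose sets $T$ cover $U$. After averaging over $(\tau_u)_{u\in U}$, each $u\in U$ must moreover be covered an even number of times. So if $U\ne\emptyset$, only the products $R_T^-R_{T'}^-$ with $U\subset T\cap T'$ remain. For $|U|\ge3$ the result is $O(B^2+A^3)$.

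\textbf{Step 2.} For all $Z>0$,
\[
Z^\beta=\sum_{j=0}^3\binom\beta j(Z-1)^j+O\big((Z-1)^4(1+Z^\beta)\big).
\]
Insert this in \eqref{cavrep} with $g=f\tau_S$, allowing $S=\emptyset$. Write $(Z-1)^j$ as $\la\prod_{u\in U}(W_u-1)\ra_0$ with $j$ new replicas. In the remainder use Jensen's inequality $Z^\beta\le\la W^\beta\ra_0$, with one more replica. By Step 1 the remainder contributes $O(N_0(|f|(B^2+A^3)))$. In the other terms we average over all $\tau_a$ and obtain
\[
N(f\tau_S)=N_0\Big(f\Big[\ell_S+\frac12\sum_{j=0}^3\binom\beta j\sum_{T,T'}\kappa_{|T|}\kappa_{|T'|}R_T^-R_{T'}^-\Big]\Big)+O\big(N_0(|f|(B^2+A^3))\big).
\]
Here $\ell_\emptyset=1$ and $\ell_S=\kappa_{|S|}R_S^-$ otherwise. The inner sum is over nonempty $T,T'\subset[r+j]$ with $T\triangle T'=S$ and $U_j\subset T\cap T'$.

The quadratic part is always $O(A^2)$. For $S=\{1,2\}$ the terms with $|T|=|T'|=2$ have $\{T,T'\}=\{\{1,c\},\{2,c\}\}$, where either $j=0$ and $3\le c\le r$, or $j=1$ and $c=r+1$. They add up to $t^2\Theta_r$, with $R^-$ in place of $R$. All other quadratic terms are $O(AB)$.

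\textbf{Step 3.} It remains to pass from $N_0$ to $N$. By the Cauchy--Schwarz inequality, $Z^{-\beta}\le\la W^{-\beta}\ra_0$ and \eqref{prod},
\[
\E'[W_1\cdots W_rZ^\beta]\ge1\big/\E'[(W_1\cdots W_r)^{-1}Z^{-\beta}]\gtrsim1.
\]
So $N_0(g)\lesssim N(g)$ for $g\ge0$, which handles the error terms. The case $S=\emptyset$ of Step 2 gives $N_0(g)=N(g)+O(N(|g|A^2))$ for $g$ not depending on the node $n$. We apply this to the main terms. Finally, replacing $R^-$ by $R$ costs $O(N(|f|)/n)$, and $1/n\le AB\le A^2$.
\end{proof}

\begin{lemma}\label{lem:sd}
Let $f$ be a monomial of degree $j\ge1$ in the variables $R_{ab}$, $a<b\le r$. Then
\[
(1-t)\nu(R_{12}f)=\frac1n\nu\Big(\frac{\partial f}{\partial R_{12}}\Big)+t^2\nu(f\Theta_r)+O\big(\nu(A^{j+1}(B+A^2))\big).
\]
\end{lemma}
\begin{proof}
By symmetry between the nodes, $\nu(R_{12}f)=\nu(\tau_1\tau_2f)$. Denoting evaluation at $R^-$ by a minus sign,
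\[
f=f^-+\frac1n\sum_{a<b}\tau_a\tau_b\Big(\frac{\partial f}{\partial R_{ab}}\Big)^-+O(A^j/n).
\]
Apply \eqref{cav2} to $f^-$. The term $\{a,b\}=\{1,2\}$ gives the derivative in the statement. The other terms contribute $O(\nu(A^j)/n)$ by \eqref{cav1}. Removing the minus signs has the same cost, and $1/n\le AB$.
\end{proof}

\section{Overlaps and their moments}\label{sec:mom}
The aim of this section is the following estimate, on which all our theorems rest.

\begin{proposition}\label{prop:main}
For every admissible law and every $m$, we have $\|A\|_m\lesssim\rho$ and $\|B\|_m\lesssim n^{-1/2}+\rho^2$.
\end{proposition}

We begin with the rough bound provided by the second moment.

\begin{lemma}\label{lem:rough}
If $n^{-1/3}\le h\le1$ and $t\le1+2h$, then $\nu(A>C\sqrt h)\lesssim\exp(-n^{1/12})$ for a constant $C$.
\end{lemma}
\begin{proof}
Write $\nu_1$ for $\nu$ at $\alpha=1$. Two independent uniform labelings have overlap $y$ with probability at most $\exp(-n(y^2/2+y^4/12))$. Also $\E\prod_e(1+\xi_e\sigma_e^1)(1+\xi_e\sigma_e^2)\le e^{ntR^2/2}$. So for $g\ge0$,
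\begin{equation}\label{second}
\E[Y^2\la g(R)\ra]\le(n+1)\max_{|y|\le1}g(y)e^{n((t-1)y^2/2-y^4/12)}.
\end{equation}
Since $hy^2\le y^4/24+6h^2$, for even $m\ge nh^2$ this gives
\[
\nu_1(R^m)^2\le\E[Y^2\la R^{2m}\ra]\le(n+1)e^{6nh^2}\max_yy^{2m}e^{-ny^4/24}\le(Cm/n)^{m/2}
\]
with an absolute constant $C$. By \eqref{dom} the same bound holds for $R_T$ when $|T|\ge2$. It holds for $|T|=1$ because one replica is uniform under $\nu_1$. By Markov's inequality, $\nu_1(|R_T|>C(x/n)^{1/4})\le e^{-x}$ for all $x\ge nh^2$.

Put $D=-\alpha^{-1}\log N(1)\ge0$ and $g=(D/n+h^2)^{1/2}$. For any event $E$ we have $N(1_E)\le\E(Y\la1_E\ra)^\alpha\le\nu_1(E)^\alpha$. Taking $x=D+nh^2$ we get
\begin{equation}\label{tail}
\nu(|R_T|>C\sqrt g)\le e^{-\alpha nh^2}\le\exp(-n^{1/12}).
\end{equation}
It remains to show that $g\lesssim h$. For $t\le1$, Jensen's inequality and \eqref{second} give $N(1)=\nu_1(Y^{\alpha-1})\ge(\E Y^2)^{\alpha-1}\ge1/(n+1)$. Thus $D\le n^{1/4}\log(n+1)\lesssim nh^2$. For $t\ge1$, \eqref{der0} and \eqref{tail} give $dD/dt\lesssim n\nu(A^2)\lesssim ng$, that is, $dg/dt\lesssim1$. Integrating from $1$ completes the proof.
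\end{proof}

The next lemma shows that only the overlaps of two replicas become critical.

\begin{lemma}\label{lem:B}
For even $m$ we have $\|B\|_m\lesssim n^{-1/2}+\|A^2\|_m$. If $h$ is as in Lemma \ref{lem:rough} and is smaller than a suitable constant depending on $m$, then
\begin{equation}\label{AB}
\|A\|_m\lesssim\|R\|_m,\qquad\|B+A^2\|_m\lesssim n^{-1/2}+\sqrt h\,\|R\|_m.
\end{equation}
\end{lemma}
\begin{proof}
Let $|S|\in\{1,3,4\}$. By symmetry $\nu(R_S^m)=\nu(\tau_S(R_S^-)^{m-1})+O(\nu(B^{m-2})/n)$. So \eqref{cav1} gives
\[
(1-\kappa_{|S|})\nu(R_S^m)\lesssim\nu(B^{m-2})/n+\nu(B^{m-1}A^2).
\]
Here $\kappa_{|S|}\le\lambda_1<1$, and larger sets are covered by \eqref{dom}. Hence
\[
\|B\|_m^m\lesssim\|B\|_m^{m-2}/n+\|B\|_m^{m-1}\|A^2\|_m,
\]
which proves the first claim. Lemma \ref{lem:rough} and $A\ge n^{-1/2}$ give $\|A^2\|_m\lesssim\sqrt h\|A\|_m$. Therefore $\|A\|_m\lesssim\|R\|_m+\|B\|_m\lesssim\|R\|_m+\sqrt h\|A\|_m$, and \eqref{AB} follows for small $h$.
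\end{proof}

From now on let $s=\sigma/\sqrt n$ and $M=\la ss^{\mathsf T}\ra$. Let $\omega_1\ge\omega_2\ge\dots\ge0$ be the eigenvalues of $M$, with orthonormal eigenvectors $z_i$. For integers $k,l\ge0$,
\begin{equation}\label{pos}
\big\la R_{12}^k\;s^1\cdot M^ls^2\big\ra=\sum_i\omega_i^l\,\big|\la(z_i\cdot s)s^{\otimes k}\ra\big|^2.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $m\ge4$ be even and let $h=\max(t-1,n^{-1/3})$. We may assume that $n$ is large and that $h$ is small enough for \eqref{AB}, since otherwise $\rho\gtrsim1$. By Lemma \ref{lem:B}, it suffices to prove $\|R\|_{m-2}\lesssim\rho$ for each such $m$. Call the given parameter $t_*$. We keep $h$ fixed and consider rescalings to $t\le1+2h$. Put $u=u(t)=\|R\|_m\ge n^{-1/2}$.

\textbf{Step 1.} By \eqref{AB} and Lemma \ref{lem:rough},
\begin{align}
\nu(A^{m-1}(B+A^2))&\lesssim u^{m-1}(n^{-1/2}+\sqrt h\,u),\label{err}\\
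\nu(A^m(B+A^2))&\lesssim\sqrt h\,u^{m-1}(n^{-1/2}+\sqrt h\,u)\lesssim u^{m-2}/n+hu^m.\notag
\end{align}
By \eqref{pos} with $l=1$,
\[
\la R_{12}^{m-1}R_{13}R_{23}\ra\ge\omega_1\la(z_1\cdot s)^m\ra^2\ge\omega_1^{m+1}.
\]
So Lemma \ref{lem:sd} with $f=R_{12}^{m-1}$ and $r=2$ yields
\begin{equation}\label{first}
(1-t)u^m+t^2\nu(\omega_1^{m+1})\le C_1(u^{m-2}/n+hu^m),
\end{equation}
with $C_1\ge1$. If $1-t_*\ge2C_1h$, then $u(t_*)^2\le2C_1/(n(1-t_*))$ and we are done. Otherwise $h\lesssim\rho$, and we consider $t\in[t_*,t_*+h]$. These laws satisfy \eqref{weak}, $t\ge\frac12$ and $|1-t|\lesssim h$.

\textbf{Step 2.} Suppose that $u\ge h$ at such a $t$. Then $1/n\le h^3\le hu^2$. Thus \eqref{first} gives $\|\omega_1\|_{m+1}\lesssim(h/u)^{1/(m+1)}u$, and the right side of \eqref{err} is $O(\sqrt h\,u^m)$. Lemma \ref{lem:sd} with $f=R_{13}^{m-3}R_{23}$ and $r=3$ reads
\[
t^2\nu(R_{13}^{m-2}R_{23}^2)=(1-t)\nu(R_{12}f)+(3-\alpha)t^2\nu(R_{13}^{m-3}R_{32}R_{24}R_{41})+O(\sqrt h\,u^m).
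\]
Comparing \eqref{pos} for $l=2$ and $l=0$, we find
\[
\la R_{13}^{m-3}R_{32}R_{24}R_{41}\ra=\la R_{13}^{m-3}\,s^1\cdot M^2s^3\ra\le\omega_1^2\la R^{m-2}\ra.
\]
By H\"older's inequality and $u\le1$,
\begin{equation}\label{secondid}
\nu(R_{13}^{m-2}R_{23}^2)\lesssim hu^{m-1}+\|\omega_1\|_m^2u^{m-2}+\sqrt h\,u^m\lesssim(h/u)^{2/(m+1)}u^m.
\end{equation}

\textbf{Step 3.} Apply Lemma \ref{lem:der} to $f=R^{m-2}$. In the derivative of $\nu(f)=N(f)/N(1)$, the term with $R_{34}^2$ and the term coming from the main part of \eqref{der0} are nonnegative. Dropping them and relabeling the replicas,
\[
\frac1n\frac d{dt}\nu(R^{m-2})\ge\frac12u^m-2\nu(R_{13}^{m-2}R_{23}^2)-Cu^{m-2}\|B\|_m^2.
\]
When $u\ge h$ we have $\|B\|_m^2\lesssim hu^2\le(h/u)u^2$. Together with \eqref{secondid}, this shows that there is a constant $K$, which we take with $K^2>2m$, such that
\[
u\ge Kh\quad\Longrightarrow\quad\frac d{dt}\nu(R^{m-2})\ge\frac n4u^m.
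\]
Let $y(t)=\|R\|_{m-2}^2\le u^2$. Then $y'\ge ny^2/(2m)$ whenever $y\ge K^2h^2$. If $y(t_*)>K^2h^2$, this inequality persists on the whole of $[t_*,t_*+h]$. Since $nh^3\ge1$, we would get
\[
\frac1{y(t_*+h)}\le\frac1{K^2h^2}-\frac{nh}{2m}<0,
\]
which is absurd. Hence $\|R\|_{m-2}\le Kh\lesssim\rho$ at $t_*$.
\end{proof}

This proves the moment bound in Theorem \ref{thm:ov}. We record the cases $f=R_{12}$ and $f=R_{13}R_{23}$ of Lemma \ref{lem:sd}:
\begin{align}
(1-t)\nu(R^2)&=\tfrac1n-(2-\alpha)t^2\nu(\tr M^3)+O\big(\rho^2(n^{-1/2}+\rho^2)\big),\label{idA}\\
t^2\nu(R_{13}^2R_{23}^2)&=(1-t)\nu(\tr M^3)+(3-\alpha)t^2\nu(\tr M^4)+O\big(\rho^3(n^{-1/2}+\rho^2)\big).\label{idB}
\end{align}
Since $\nu(\tr M^3)=\nu(R_{12}R_{23}R_{31})\lesssim\rho^3$, the first of these gives
\begin{equation}\label{sub}
n\nu(R^2)=\frac1{1-t}+O\big(n^{-1/2}(1-t)^{-5/2}\big)\qquad\text{for }t\le1-n^{-1/3}.
\end{equation}

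\section{Calculation of fractional moments and completion of the proof of Theorem \ref{thm:lr}}\label{sec:frac}
Write $\Lambda(\alpha)=\log\E_{\PP_n'}Y_n^\alpha=\log N(1)$.

\medskip\noindent\textbf{Proof of part i).}
We integrate \eqref{der0} from $0$ to $t$. By \eqref{sub}, the integral of $\frac n4\nu(R^2)$ up to $\min(t,1-n^{-1/3})$ is $v/2+O(1)$. By Proposition \ref{prop:main}, the rest of this integral and the integral of $n\nu(B^2)\lesssim1+n\rho^4$ are both $O(1+n(t-1)_+^3)$.\hfill$\square$

\medskip\noindent\textbf{Proof of part ii).}
Here $v\to\infty$ and $v\le\log n$. Fix $x>0$. Part i) with $\alpha=x/\sqrt v$ and $\alpha=1-x/\sqrt v$ gives
\[
\E_{\PP_n'}\exp\Big(x\,\frac{\log Y_n+v/2}{\sqrt v}\Big)\to e^{x^2/2},\qquad
\E_{\PP_n}\exp\Big(-x\,\frac{\log Y_n-v/2}{\sqrt v}\Big)\to e^{x^2/2}.
\]
If moment generating functions converge on an open interval to that of a random variable, then there is convergence in distribution, even when the interval does not contain $0$ \cite{MRS}.\hfill$\square$

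\medskip\noindent\textbf{Proof of part iii).}
Now $v=\frac16\log n+O(1)$. With $\alpha=\frac12$,
\[
1-\mathrm{TV}(\PP_n,\PP_n')=\E_{\PP_n'}\min(1,Y_n)=e^{\Lambda(1/2)}\,\nu\big(e^{-|\log Y_n|/2}\big).
\]
Part i) gives $\Lambda(\frac12)=-\frac1{48}\log n+O(1)$, and hence the upper bound. It also gives $\Lambda(\frac12\pm v^{-1/2})-\Lambda(\frac12)=O(1)$, so that $\nu(|\log Y_n|)=O(\sqrt v)$. The lower bound follows from Jensen's inequality.\hfill$\square$

\section{Comparison with a Gaussian model and completion of the proofs of Theorems \ref{thm:ov} and \ref{thm:kl}}\label{sec:univ}
In the rest of the paper $\alpha=1$, so that $N=\nu$. Put $x(t)=\nu(R^2)=n^{-2}\sum_{i,j}\nu(\la\sigma_i\sigma_j\ra^2)$. This is nondecreasing under rescaling. Indeed, for $\gamma<1$, replace each observation with probability $1-\gamma$ by an independent copy of $\xi$, and then multiply it by $\gamma$. This turns the planted model for $\xi$ into the one for $\gamma\xi$, and conditional expectation contracts $L^2$.

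Let $F=\E[Y\log Y]$, which for the block model is $\mathrm{KL}(\PP_n\|\PP_n')$. Expanding $(1+y)\log(1+y)$ at $y=\xi_e\la\sigma_e\ra_e$, we get as in \eqref{flow}
\begin{equation}\label{Fflow}
\dot F=\sum_{k\ge2}\frac{(-1)^k}{k(k-1)}\dot\kappa_k\,\Gamma(1;[k]).
\end{equation}
By \eqref{gam}, \eqref{gam3} and Proposition \ref{prop:main}, it follows that
\begin{equation}\label{Fcomp}
\frac{dF}{dt}=\frac n4x(t)+O(1+n\rho^4),\qquad F-\tilde F=O(1+n\rho^4).
\end{equation}
Here $\tilde F$ belongs to any other admissible law with the same $t$. For the second estimate we move along the segment between the two laws, on which $\dot\kappa_2=0$. Inside the window one can be more precise.

\begin{lemma}\label{lem:dec}
Fix $K$, a set $S$ of size $k\ge2$ and a bounded Lipschitz function $g$. Let $f=g(n^{1/3}R)$. Uniformly over admissible laws with $t\le1+Kn^{-1/3}$,
\[
2\Gamma(f;S)=n\nu(fR_S^2)-(1+\kappa_k)\nu(f)+o(1).
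\]
For $k\ge3$ this equals $\nu(f)\kappa_k^2/(1-\kappa_k)+o(1)$.
\end{lemma}
\begin{proof}
For fixed $V\ne\emptyset$, \eqref{edge} and symmetry give $N_e(f\sigma_e^V)=\nu(fR_V^2)+O(1/n)=o(1)$. Apply \eqref{edge} to $f\sigma_e^S$. By dominated convergence only the term $T=S$, $j=0$ matters in the sum, so
\[
\nu(f\sigma_e^S)=N_e(f\sigma_e^S)+\tfrac1n\big(\kappa_k\nu(f)+o(1)\big).
\]
Summing over $e$ proves the first claim. Now let $k\ge3$. We have $f=f^-+O(n^{-2/3})$, where $f^-=g(n^{1/3}R_{12}^-)$. By symmetry and \eqref{cav1},
\begin{align*}
\nu(fR_S^2)&=\tfrac1n\nu(f)+\nu(f^-R_S^-\tau_S)+O(n^{-2/3}\nu(B))\\
&=\tfrac1n\nu(f)+\kappa_k\nu(fR_S^2)+O\big(n^{-2/3}\nu(B)+\nu(BA^2)\big).
\end{align*}
The error is $O(n^{-7/6})$ by Proposition \ref{prop:main}. So $n\nu(fR_S^2)=\nu(f)/(1-\kappa_k)+o(1)$.
\end{proof}

In the \emph{Gaussian model} one observes $H=W+\theta ss^{\mathsf T}$, where $s=\sigma/\sqrt n$ and $W$ is a GOE matrix with off-diagonal variance $1/n$. The diagonal carries no information. Given $\sigma_e$, the entry $H_e$ has density $1+\sigma_e\tanh(\theta H_e)$ with respect to its unconditional law. Let $\xi$ be $\tanh(\theta H_e)$ under the unconditional law, conditioned on $|H_e|\le n^{-1/4}$. Then $n\E\xi^2=\theta^2+O(1/n)$. So for $t$ near $1$ we can choose $\theta^2=t+O(1/n)$ to obtain an admissible law with parameter $t$. We call it the \emph{Gaussian law}. Its planted model is the Gaussian model conditioned on an event which is independent of $\sigma$ and has probability $1-O(n^2e^{-c\sqrt n})$. The following is proved in the Appendix.

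\begin{proposition}\label{prop:gauss}
Consider the Gaussian model with $\theta\to1$.

\noindent i) If $n^{1/3}(\theta^2-1)\to w$, then $n^{1/3}R\stackrel d\to Q_w$.

\noindent ii) If $n^{1/3}(\theta^2-1)\to\infty$, then $\E R^2\ge(1-o(1))(\theta^2-1)^2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:ov}]
Part i) follows from \eqref{sub}.

For part ii), move along the segment from the given law to the Gaussian law with the same $t$. For $f$ as in Lemma \ref{lem:dec}, \eqref{flow} reads
\[
\dot\nu(f)=\sum_{k\ge3}\dot\kappa_k\sum_{T\subset\{1,2\}}(-1)^{k-|T|}\Gamma(f;T\cup U_{k-|T|}).
\]
By Lemma \ref{lem:dec} the four values of $\Gamma$ in an inner sum agree up to $o(1)$, and their signs cancel. They are bounded uniformly in $k$ by \eqref{gam3}, and $|\dot\kappa_k|\lesssim\lambda_0^k$. So $\dot\nu(f)=o(1)$ uniformly on the segment, and Proposition \ref{prop:gauss} i) gives convergence in distribution. The moments converge by Proposition \ref{prop:main}.

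For part iii) let $\ep=t-1$ and fix $\delta\in(0,1)$. Note that $1/n+\ep^4=o(\ep^3)$. Enlarging $\lambda_0$ slightly, we may assume that the rescalings used below are admissible.

\emph{Lower bound.} Let $\tilde x$ refer to the Gaussian law with parameter $t-\delta\ep$ and to its rescalings. By \eqref{Fcomp}, the integrals of $x$ and $\tilde x$ over $[t-\delta\ep,t]$ differ by $o(\ep^3)$. By monotonicity and Proposition \ref{prop:gauss} ii),
\[
x(t)\ge\tilde x(t-\delta\ep)-o(\ep^2)\ge((1-\delta)^2-o(1))\ep^2.
\]

\emph{Upper bound.} Write $m_{ij}=\la\sigma_i\sigma_j\ra$, and put
\[
V=\la R_{12}^2(R_{12}^2-2R_{13}^2+R_{34}^2)\ra=n^{-4}\sum_{i,j,k,l}\big(\la\sigma_i\sigma_j\sigma_k\sigma_l\ra-m_{ij}m_{kl}\big)^2.
\]
On $[t,t+\delta\ep]$ we have $x\lesssim\ep^2$, and \eqref{der} gives $\nu(V)=2x'/n+o(\ep^4)$. By the mean value theorem, $\nu(V)=o(\ep^4)$ at some $t'$ in this interval. We work at $t'$. Exchanging $j$ and $k$ in the definition of $V$ shows that
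\[
2\big((\tr M^2)^2-\tr M^4\big)=n^{-4}\sum_{i,j,k,l}(m_{ij}m_{kl}-m_{ik}m_{jl})^2\le4V.
\]
Since $\tr M^4\le(\tr M^2)^{1/2}\tr M^3$, we have
\[
(\tr M^2)^{3/2}-\tr M^3\le\frac{(\tr M^2)^2-\tr M^4}{(\tr M^2)^{1/2}}\le(2V)^{3/4}.
\]
Now $x=\nu(\tr M^2)$, so Jensen's inequality and \eqref{idA} give
\[
x(t')^{3/2}\le\nu(\tr M^3)+o(\ep^3)\le(t'-1)x(t')+o(\ep^3).
\]
Hence $x(t)\le x(t')\le((1+\delta)^2+o(1))\ep^2$. Finally let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kl}]
For part i), integrate \eqref{Fflow} along the rescalings from $0$ to $t$. Lemma \ref{lem:dec} with $f=1$, and dominated convergence in $k$, give
\[
F=\frac14\int_0^t(nx(t')-1-t')\,dt'+\sum_{k\ge3}\frac{(-1)^k}{k(k-1)}\int_0^{\kappa_k}\frac{y^2\,dy}{2(1-y)}+o(1).
\]
In the block model
\[
\kappa_k=t\lambda_n^{k-2}\Big[1-\hat p_n+\hat p_n\Big(\frac{-\hat p_n}{1-\hat p_n}\Big)^{k-2}\Big]\to\lambda^{k-2}\qquad(k\ge3),
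\]
because $\hat p_n\to0$ if $\lambda\ne0$. So the series tends to $c(\lambda)$. By \eqref{sub}, the integral of $nx$ over $[0,1-Kn^{-1/3}]$ is $\frac13\log n-\log K+O(K^{-3/2})$. By Theorem \ref{thm:ov} ii) and bounded convergence, its integral over $[1-Kn^{-1/3},t]$ tends to $\int_{-K}^w\E Q_u^2\,du$. Now let $K\to\infty$. The limit defining $\Phi$ exists because \eqref{sub} gives $\E Q_u^2=|u|^{-1}+O(|u|^{-5/2})$ for $u\le-1$.

For part ii), letting $\alpha\uparrow1$ in Theorem \ref{thm:lr} i) gives $F=\frac1{12}\log n+O(1)$ at $t=1$. Let $\ep=t-1$. By Theorem \ref{thm:ov}, the functions $y\mapsto x(1+y\ep)/\ep^2$ are bounded on $(0,1]$ and converge to $y^2$. So by \eqref{Fcomp}, $F$ increases by $(1+o(1))n\ep^3/12$ between $1$ and $t$.
\end{proof}

\section{Proof of the reconstruction bounds}\label{sec:rec}
\begin{proof}[Proof of Theorem \ref{thm:rec}]
Let $\hat s=\hat\sigma/\sqrt n$. The $L^2$ distance between $\mathrm{ov}(\sigma,\hat\sigma)$ and $s\cdot\hat s$ is at most $n^{-1/2}=o(\sqrt\rho)$, so we may work with $s\cdot\hat s$. The upper bound follows from
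\[
\E(s\cdot\hat s)^2=\E[\hat s\cdot M\hat s]\le\nu(\omega_1)\le\nu(R^2)^{1/2}\lesssim\rho.
\]

Now let $t\to1$ with $w_n$ bounded below. Constants may depend on this bound. We have $|1-t|\lesssim\rho$ and $1/n\lesssim\rho^3$. Also $x(t)\gtrsim\rho^2$, by \eqref{sub} and monotonicity when $w_n$ is bounded, and by Theorem \ref{thm:ov} iii) when $w_n\to\infty$. In \eqref{idB} we use $\nu(R_{13}^2R_{23}^2)\ge x^2$ and $\nu(\tr M^3)^2\le x\,\nu(\tr M^4)$. This gives $\rho^4\lesssim\rho^2\nu(\tr M^4)^{1/2}+\nu(\tr M^4)$, so that $\nu(\tr M^4)\gtrsim\rho^4$.

Draw $s'$ from the posterior and put $g=Ms'$. Then $\E(g\cdot s)^2=\nu(\tr M^4)\gtrsim\rho^4$. In order to round $g$ we check that its coordinates are spread out. With $f=R_{15}R_{25}R_{35}R_{45}$ we have $\E\sum_ig_i^4=\nu(R_{1234}f)/n$. By symmetry and \eqref{cav1},
\[
(1-\kappa_4)\nu(R_{1234}f)\lesssim\nu(A^3)/n+\nu(A^6)\lesssim\rho^6.
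\]
Let $b=K(\rho^3/n)^{1/2}$ and $\bar g_i=g_i1_{\{|g_i|>b\}}$. Then $\E|\bar g|^2\le b^{-2}\E\sum_ig_i^4\lesssim\rho^3/K^2$. Moreover $\E[\omega_1^2|g|^2]\le\nu((\tr M^2)^{5/2})\lesssim\rho^5$. Therefore
\[
\E(\bar g\cdot s)^2\le\E[\omega_1|g||\bar g|]\lesssim\rho^4/K.
\]
For a large constant $K$ it follows that $\E((g-\bar g)\cdot s)^2\gtrsim\rho^4$. Given $g$, choose independent signs $\hat\sigma_i$ with means $(g_i-\bar g_i)/b$. Then
\[
\E(s\cdot\hat s)^2\ge\frac{\E((g-\bar g)\cdot s)^2}{nb^2}\gtrsim\rho.
\]
Fixing the best value of the auxiliary randomness gives a deterministic estimate.
\end{proof}

\section{Appendix}
Here we prove Proposition \ref{prop:gauss}. The first two subsections adapt to the planted law the approach of Du and Huang \cite{DH1,DH2}. A renormalized sum similar to $D$ below appears in \cite{LS}.

\subsection{The spherical model and the limit law}
Let $n^{1/3}(\theta^2-1)\to w$. Let $\mu_1\ge\dots\ge\mu_n$ be the eigenvalues of $H$, and put $a_i^{(n)}=n^{2/3}(2-\mu_i)$. We use two known results.
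\begin{enumerate}
\item (Bloemendal and Vir\'ag \cite{BV}.) The sequence $(a_i^{(n)})$ converges in finite dimensional distributions to the eigenvalues $a_1<a_2<\cdots$ of the operator $-\frac{d^2}{dx^2}+x+2b'(x)$ on $[0,\infty)$ with boundary condition $f'(0)=-\frac w2f(0)$. Here $b$ is a standard Brownian motion, and $a_i\to\infty$ almost surely.
\item (Bourgade et al.\ \cite[Theorem 1.1]{BMP}.) At $z=2+\ii\eta$, with $\eta>0$ smaller than a constant, the Stieltjes transforms of the empirical spectral law of $W$ and of the semicircle law differ by $O(1/(n\eta))$ in $L^1$.
\end{enumerate}
By interlacing, the second result holds for $H$ as well. The integral of $(z-\mu)^{-1}$ against the semicircle law is $1-\sqrt{z-2}+O(|z-2|)$. Taking $\eta=Tn^{-2/3}$, we get for each $T\ge1$
\begin{equation}\label{local}
\limsup_n\E\Big|\sum_i\frac1{a_i^{(n)}+\ii T}-n^{1/3}+\sqrt{\ii T}\Big|\le\frac CT.
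\end{equation}
The imaginary part gives $\limsup_n\E\sum_i((a_i^{(n)})^2+T^2)^{-1}\lesssim T^{-1/2}$. Hence $\sum_{i>k}(a_i^{(n)})^{-2}\to0$ in probability when $n\to\infty$ and then $k\to\infty$. By Fatou's lemma the same holds for the limit sequence. Define
\[
\gamma_i=\frac1{a_i-a_1+1},\qquad D_T=\frac w2+\sqrt{\frac T2}-\sum_i\Big(\gamma_i-\frac{a_i}{a_i^2+T^2}\Big).
\]
Define $\gamma^{(n)}$ and $D_T^{(n)}$ in the same way from $a^{(n)}$, with $\gamma_i^{(n)}=0$ for $i>n$. The summands are $O(a_i^{-2})$ for fixed $T$ and bounded $a_1$. So $(\gamma^{(n)},D_T^{(n)},D_{T'}^{(n)})$ converges in distribution to $(\gamma,D_T,D_{T'})$ in $\ell^2\times\mathbb R^2$.

Let $D^{(n)}=\theta n^{1/3}-\sum_i\gamma_i^{(n)}$. The real part of \eqref{local} gives $\limsup_n\E|D^{(n)}-D_T^{(n)}|\le C/T$. By Fatou's lemma $\E|D_T-D_{T'}|\le C/T+C/T'$. Thus $D_T$ has a limit $D$ in probability as $T\to\infty$, and
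\begin{equation}\label{gD}
(\gamma^{(n)},D^{(n)})\stackrel d\to(\gamma,D)\qquad\text{in }\ell^2\times\mathbb R.
\end{equation}
Also $\sum_i\gamma_i=\infty$ almost surely, since otherwise $D_T$ would tend to infinity.

\begin{definition}\label{def:Q}
Given $(\gamma,D)$, let $y_i,y_i'$ be independent $N(0,\gamma_i)$ variables, and condition on
\[
\sum_i(y_i^2-\gamma_i)=\sum_i(y_i'^2-\gamma_i)=D.
\]
The law of $Q_w$ is the conditional law of $\sum_iy_iy_i'$, averaged over $(\gamma,D)$.
\end{definition}

To make this precise, let $\chi_\gamma(u,u',b)$ be the joint characteristic function of these three sums before conditioning. The sums converge in $L^2$, and $\chi_\gamma$ is continuous in $\gamma\in\ell^2$. It is a product over $i$ of characteristic functions of centered Gaussian quadratic forms. The matrix of the $i$th form has an eigenvalue of modulus at least $\gamma_i\max(|u|,|u'|)$, so the $i$th factor has modulus at most $(1+4\gamma_i^2\max(u^2,u'^2))^{-1/4}$. The first five factors give an integrable bound. Therefore
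\[
\psi(\gamma,D;b)=\iint e^{-\ii(u+u')D}\chi_\gamma(u,u',b)\,du\,du'
\]
is jointly continuous where $\gamma_1,\dots,\gamma_5>0$. The conditional law in Definition \ref{def:Q} is the one with characteristic function $\psi(\gamma,D;b)/\psi(\gamma,D;0)$.

The denominator is $(2\pi)^2$ times the square of the density of $\sum_i(y_i^2-\gamma_i)$ at $D$, and it is positive. Indeed, the sum of the first five terms has a continuous density which is positive on a right half line. The sum of the other terms is unbounded below, because $\sum_i\gamma_i=\infty$.

In the \emph{spherical model}, $s$ is uniform on the unit sphere. This does not change the law of the spectrum of $H$. The posterior density is proportional to $\exp(n\theta\,s\cdot Hs/2)$. So the coordinates of $\sqrt\theta\,n^{1/6}s$ in an eigenbasis of $H$ are independent $N(0,\gamma_i^{(n)})$ variables $y_i$, conditioned on $\sum_i(y_i^2-\gamma_i^{(n)})=D^{(n)}$. For two replicas $\sum_iy_iy_i'=\theta n^{1/3}R$. By \eqref{gD}, the continuity of $\psi$ and L\'evy's theorem,
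\begin{equation}\label{sph}
n^{1/3}R\stackrel d\to Q_w\qquad\text{in the spherical model.}
\end{equation}

\subsection{From the sphere to the cube}
\begin{proof}[Proof of Proposition \ref{prop:gauss} i)]
Let $\E_0$ refer to $H=W$, and put $Y_s=\exp(n\theta\,s\cdot Hs/2-n\theta^2/4)$. Let $Y^{\rm c}$ and $Y^{\rm s}$ be the averages of $Y_s$ over the normalized cube and over the sphere, and let $\la\cdot\ra_{\rm c}$ and $\la\cdot\ra_{\rm s}$ be the two posteriors. Put $\E_{\rm s}[\,\cdot\,]=\E_0[Y^{\rm s}\,\cdot\,]$ and $X=Y^{\rm c}/Y^{\rm s}$. The overlap in the Gaussian model has the law given by $\E_{\rm s}[X\la\cdot\ra_{\rm c}]$. Under this law $n^{1/3}R$ is tight, by Proposition \ref{prop:main} for the Gaussian law.

By rotation invariance, $J(r)=\E_0[Y_sY_{s'}/Y^{\rm s}]$ depends only on $r=s\cdot s'$. Let $p_{\rm c}$ be the mass function of the overlap of two uniform points of the cube, and $p_{\rm s}(r)\propto(1-r^2)^{(n-3)/2}$ the corresponding density for the sphere. Then $\pi=Jp_{\rm s}$ is the density of $R$ in the spherical model. For $f=g(n^{1/3}R)$, with $g$ continuous, compactly supported and $0\le g\le1$,
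\begin{equation}\label{riem}
\E_{\rm s}[X^2\la f\ra_{\rm c}]=\sum_rg(n^{1/3}r)J(r)p_{\rm c}(r)=(1+o(1))\frac2n\sum_rg(n^{1/3}r)\pi(r).
\end{equation}
The sums are over $r\in\{-1,-1+\frac2n,\dots,1\}$. The last step uses Stirling's formula: both $\frac n2p_{\rm c}(r)$ and $p_{\rm s}(r)$ equal $(1+o(1))\sqrt{n/2\pi}\,e^{-nr^2/2}$ for $r=O(n^{-1/3})$.

To replace the sum by an integral, shift the Gaussian matrix. This gives $J(r)=e^{n\theta^2r^2/2}I(r)$, where
\[
I(r)=\E\big[1/Y^{\rm s}\big(W+\theta(1+r)e_+e_+^{\mathsf T}+\theta(1-r)e_-e_-^{\mathsf T}\big)\big]
\]
and $e_\pm$ are the unit vectors along $s\pm s'$. By invariance we may keep $e_\pm$ fixed while differentiating in $r$. The derivative of $\log Y^{\rm s}$ is $\frac{n\theta^2}2\la(s^3\cdot e_+)^2-(s^3\cdot e_-)^2\ra_{\rm s}$. In the spherical model, the law of $H$ given two replicas $s,s'$ has density proportional to $Y_sY_{s'}/Y^{\rm s}$ with respect to the GOE. So for $|r|\le\frac12$,
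\[
|\pi'(r)|\lesssim n\,\pi(r)\big(|r|+\E[R_{13}^2+R_{23}^2\mid R_{12}=r]\big),
\]
with the expectation taken in the spherical model. By \eqref{sph}, $\int_{|r|\le1/2}|\pi'|=o(n)$. Hence \eqref{riem} converges to $\E g(Q_w)$.

Given $\delta\in(0,\frac12)$, use tightness to choose $g$ with $\E_{\rm s}[X\la f\ra_{\rm c}]\ge1-\delta^2$. The event $\Omega=\{\la f\ra_{\rm c}\ge1-\delta\}$ then satisfies
\[
\E_{\rm s}[X1_\Omega]\ge1-\delta,\qquad\E_{\rm s}[X^21_\Omega]\le\frac{1+o(1)}{1-\delta}.
\]
So $\E_{\rm s}(X1_\Omega-1)^2\le4\delta+o(1)$ and $\E_{\rm s}[X1_{\Omega^c}]\le\delta$. It follows that $\E_{\rm s}|X-1|\to0$. Since $X\le X^2+|X-1|$, every $g$ as above satisfies $\limsup\E_{\rm s}[X\la f\ra_{\rm c}]\le\E g(Q_w)$. Thus every subsequential limit law of $n^{1/3}R$ is a probability measure which is at most the law of $Q_w$, and so equals it.
\end{proof}

\subsection{The top eigenvector above the window}
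\begin{proof}[Proof of Proposition \ref{prop:gauss} ii)]
Let $\ep=\theta^2-1$, and write $\mu_1(\theta)$ for the top eigenvalue of $W+\theta ss^{\mathsf T}$. We first show that
\begin{equation}\label{top}
\E\mu_1(\theta)=\theta+\theta^{-1}+o(\ep^2).
\end{equation}
By invariance we may take $s=e_1$. An orthogonal conjugation fixing $e_1$ makes $W$ tridiagonal, with centered diagonal and with off-diagonal entries distributed as $\chi_{n-k}/\sqrt n$, $1\le k<n$ \cite{DE}. The $k$th of these has mean at least $1-(k+1)/n$. The test vector $(\theta^{-k})_{k\le n}$ now gives $\E\mu_1(\theta)\ge\theta+\theta^{-1}-O(1/(n\ep))$.

For the upper bound let $g$ be a standard Gaussian vector. On the unit sphere the increments of $y\cdot Wy$ have variance at most that of the increments of $2g\cdot y/\sqrt n$. Let $\eta=n^{-1/3}$. The Sudakov--Fernique inequality and $2g_1y_1/\sqrt n\le\eta y_1^2+g_1^2/(n\eta)$ give
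\[
\E\mu_1(\theta)\le\frac1{n\eta}+\E\max_{0\le c\le1}\Big[(\theta+\eta)(1-c^2)+\frac{2c|g|}{\sqrt n}\Big]\le\frac1{n\eta}+\theta+\eta+\frac1{\theta+\eta}.
\]
As $\eta=o(\ep)$, this proves \eqref{top}.

Let $z$ be a top unit eigenvector of $H$, and let $\theta'=\theta-\delta\ep$ with $\delta\in(0,\frac14)$ fixed. Then $\mu_1(\theta')\ge\mu_1(\theta)-\delta\ep(z\cdot s)^2$. Applying \eqref{top} at $\theta$ and $\theta'$ gives $\E(z\cdot s)^2\ge(1-\delta-o(1))\ep$. Since $z$ is a function of $H$,
\[
\E R^2=\E\tr M^2\ge(\E[z\cdot Mz])^2=(\E(z\cdot s)^2)^2.
\]
Letting $\delta\to0$ completes the proof.
\end{proof}

\end{document}
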